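\documentclass[reqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\Ent}{\mathsf H}
\newcommand{\KL}{\mathsf D}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title{A linear number of Steiner symmetrizations\\ makes a convex body almost round}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that linearly many Steiner symmetrizations turn any convex body into an almost exact ball: if $n$ is large and $K\subset\R^n$ has the volume of the unit ball $B$, then $8n$ symmetrizations place it between $(1-n^{-c})B$ and $(1+n^{-c})B$, and $Cn$ symmetrizations reduce $|K\Delta B|/|B|$ to $n^{-c}$. The order $n$ is optimal in both statements.
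\end{abstract}

\section{Introduction}

Let $K\subset\R^n$ be a convex body and $u$ a unit vector. The \emph{Steiner symmetral} $S_uK$ is obtained by sliding each chord of $K$ parallel to $u$ along its line until its midpoint lies in $u^\perp$. It is a convex body of the same volume. Write $|\cdot|$ for Lebesgue measure and $B$ for the Euclidean unit ball, and assume $|K|=|B|$. It is classical that, for every $\e>0$, finitely many symmetrizations turn $K$ into a body $K'$ with
\begin{equation}\label{eq:round}
(1-\e)B\subset K'\subset(1+\e)B .
\end{equation}
We are interested in how many are needed when the dimension is large.

The first bound, of order $(C\sqrt n/\e^2)^n$, is due to Hadwiger \cite{H}. If one asks only for a ball up to a constant factor, Bourgain, Lindenstrauss and Milman \cite{BLM} showed that $Cn\log n$ steps suffice, and Klartag and Milman removed the logarithm.

\begin{theorem}[\cite{KM}]\label{thm:KM}
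There is an absolute constant $R>1$ such that every convex body $K\subset\R^n$ with $|K|=|B|$ can be transformed by $3n$ Steiner symmetrizations into a body $K'$ with $R^{-1}B\subset K'\subset RB$.
\end{theorem}

For Minkowski symmetrization, which acts linearly on support functions, more is true: Klartag \cite{K1} proved that $5n$ steps give a ball up to a factor $1+O(\log\log n/\sqrt{\log n})$. For Steiner symmetrization, the best published estimate with a factor close to $1$ is, as far as we know, the following.

\begin{theorem}[\cite{K2}]\label{thm:K}
For $0<\e<1/2$, the inclusions \eqref{eq:round} can be achieved with $Cn^4\log^2(1/\e)$ Steiner symmetrizations.
\end{theorem}

Klartag conjectured in \cite{K2} that $Cn\log(1/\e)$ steps suffice. See \cite{FS} for another approach to polynomial bounds, and \cite{BF,CD} for random directions.

These works leave open whether $O(n)$ Steiner symmetrizations can produce a ball up to an error that tends to zero, and the conjectured bound does not decide this. The same question arises for the symmetric difference $|K'\Delta B|/|B|$. Since \eqref{eq:round} controls this quantity only when $\e$ is of order $1/n$, the conjectured bound would give $Cn\log n$ steps even for a fixed accuracy. We answer both questions.

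\begin{theorem}\label{thm:main}
There are absolute constants $n_0$ and $C_0$ such that the following holds for every $n\ge n_0$ and every convex body $K\subset\R^n$ with $|K|=|B|$.
\begin{enumerate}
\item[(i)] At most $8n$ Steiner symmetrizations transform $K$ into a body $K'$ with
\[
(1-n^{-1/55})B\subset K'\subset(1+n^{-1/55})B .
\]
\item[(ii)] At most $C_0n$ Steiner symmetrizations transform $K$ into a body $K'$ which satisfies these inclusions and also
\[
|K'\Delta B|\le n^{-1/5000}|B| .
\]
\end{enumerate}
\end{theorem}

The order $n$ cannot be lowered. Let $K$ be an ellipsoid with $n-1$ semi-axes of length $L$. Given $n-2$ directions, some unit vector $v$ in the span of the long axes is orthogonal to all of them. The corresponding symmetrizations do not change the distribution of $\langle x,v\rangle$ on the body, so $|K'\cap B|\le C(n)/L$. Thus, in both distances, the optimal number of steps has order $n$ uniformly for $n^{-1/5000}\le\e\le1/2$, with no factor $\log(1/\e)$.

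Independent uniform directions do not achieve this. After $N$ such steps, a translate of $B$ by a unit vector becomes $B+z_N$, with $\E\log|z_N|^{-2}\le N/(n-3)$. If $N=o(n\log n)$, then $|z_N|=n^{-o(1)}$ in probability, and the two balls are almost disjoint in measure. Burchard and Fortier \cite{BF} asked whether it helps to use orthonormal frames, or to adapt the directions to the data. Our construction does both, and saves a factor $\log n$ for convex bodies.

We have not optimized the constants or the exponents. We make no claim about accuracies finer than those in the theorem.

The proof of (ii) has several ingredients in common with the work of Figalli and Jerison \cite{FJ} on the stability of the Brunn--Minkowski inequality, which builds on that of Christ \cite{C}. There a global deficit is distributed over lines by Fubini's theorem, a one-dimensional stability estimate controls most fibers and their midpoints, the combined Steiner--Schwarz symmetral $A^\natural$ records the distribution of the fiber lengths, and one inducts on the dimension through parallel slices. Following them, we look at fibers and their midpoints and use the notation $A^\natural$, here for the deficit in the moment of inertia. Our main difficulty is that the total loss over all $n$ levels of the induction must tend to zero.

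Section \ref{sect:outline} contains the notation and a sketch of the argument. The technical results are stated in Section \ref{sect:tech} and used in Section \ref{sect:main} to prove Theorem \ref{thm:main}. The longer proofs are in Section \ref{sect:proofs}.

\section{Notation and outline of the proof}\label{sect:outline}

The letters $C,c$ denote positive absolute constants, $R$ is the constant of Theorem \ref{thm:KM}, and $n$ is large. In any dimension, $G$ is a standard Gaussian vector, $\gamma$ is its density or its law, and $\sigma$ is the uniform probability measure on the unit sphere. We write $\E_u$ for the average over $u\sim\sigma$, $x_u:=\langle x,u\rangle$, and $x_F$ for the projection of $x$ on a subspace $F$. Differential entropy is denoted by $\Ent$ and relative entropy by $\KL(\cdot\|\cdot)$. The Hellinger distance between two laws is $d(p,q):=\|\sqrt p-\sqrt q\|_2$. Recall that $d^2$ is jointly convex, and does not increase when the same random map is applied to both laws.

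Given a convex body $A$, let $A^*$ be the centered ball of the same volume. Given also $u$, we obtain $A^\natural$ from $S_uA$ by replacing each section orthogonal to $u$ with the ball of the same measure centered on $\R u$. It is convex by Brunn's theorem. These operations preserve volume and inclusions, and they fix centered balls.

If $0$ is interior to $K$, let $\|\cdot\|_K$ be the gauge and $h_K$ the support function. Set
\[
I(K):=\int_K|x|^2dx,\qquad M(K):=\Bigl(\int\|\theta\|_K^2\,d\sigma\Bigr)^{1/2},\qquad M^*(K):=\int h_K\,d\sigma .
\]
If $|K|=|B|$, let $X_K$ have the log-concave density $f_K(x):=(2\pi)^{-n/2}e^{-\|x\|_K^2/2}$. Then $\|X_K\|_K$ has the law of $|G|$. Also, $X_K$ has the law of $\chi_{n+2}Z$, where $Z$ is uniform on $K$ and $\chi_{n+2}$ is an independent chi variable with $n+2$ degrees of freedom. Hence
\begin{equation}\label{eq:D}
D(K):=\KL(f_K\|\gamma)=\frac{\E|X_K|^2-n}2=\frac n2\Bigl(\frac{I(K)}{I(B)}-1\Bigr),
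\end{equation}
and Pinsker's inequality gives
\begin{equation}\label{eq:pinsker}
\frac{|K\Delta B|}{|B|}=\int|f_K-\gamma|\le\sqrt{2D(K)} .
\end{equation}
On each line parallel to $u$, the function $f_{S_uK}$ is the symmetric decreasing rearrangement of $f_K$. So, if $X=X_K$ and $X'=X_{S_uK}$, then $|X'_u|$ is stochastically smaller than $|X_u|$, and
\begin{equation}\label{eq:steiner}
X'_{u^\perp}\text{ has the law of }X_{u^\perp},\qquad \E(X'_u)^2\le\E\Var(X_u\mid X_{u^\perp}).
\end{equation}

Besides Theorem \ref{thm:KM}, we use the following known facts.
\begin{enumerate}
\item[(F1)] A $1$-Lipschitz function on $S^{m-1}$, or on $SO(m)$ with the Hilbert--Schmidt metric, differs from its mean by more than $\lambda$ with probability at most $2e^{-cm\lambda^2}$ \cite{MS}.
\item[(F2)] If $Y$ is log-concave in $\R^m$ and $g$ is locally Lipschitz, then by \cite{K4}
\[
\Var g(Y)\le C\log(2m)\,\|\Cov Y\|_{\rm op}\,\E|\nabla g(Y)|^2.
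\]
\item[(F3)] If $X$ has density $e^{-W}\gamma$ with $W$ locally Lipschitz, there is a coupling with $\E|X-G|^2\le2\KL(X\|\gamma)\le\E|\nabla W(X)|^2$ (Talagrand, Gross). A density on $\R$ with Fisher information $J$ has entropy at least $\frac12\log(2\pi e/J)$ (Stam). See \cite{BGL}.
\item[(F4)] Symmetric decreasing rearrangement is an $L^2$ contraction and does not increase the Dirichlet integral. For $m\ge2$ and $A\subset\R^m$, the integral $\iint_{A\times A}|x-x'|^{2-m}$ does not decrease when $A$ is replaced by $A^*$ (Riesz). See \cite{LL}.
\end{enumerate}

\subsection*{Outline of the proof of Theorem \ref{thm:main}}

\emph{Step 1.} Theorem \ref{thm:KM} and one orthonormal frame bound the radii of $K$ and the covariance of $X_K$.

\emph{Step 2.} After a slight smoothing, every subspace contains a direction along which most fibers of $f_K$ are nearly Gaussian. We symmetrize in that direction and pass to the slices orthogonal to it. The chain rule for entropy adds up the errors of this induction, and the smoothing is paid for only once. Gaussian smoothing is familiar from \cite{K3}.

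\emph{Step 3.} We turn the ellipsoid of inertia into a ball. This gives $D(K)=o(n)$.

\emph{Step 4.} It follows that $M$ and $M^*$ are close to $1$. Two more frames bring the circumradius down to $M^*$ and the inradius up to $1/M$. For the circumradius we compare with Minkowski symmetrization along random and flat frames, an idea of Klartag \cite{K1,K2}. For the inradius we describe the symmetral by a game. This proves (i).

\emph{Step 5.} We slice again, now along a random frame. The deficit left at the end is essentially a sum of the deficits of $A^\natural$, where $A$ runs over slices of decreasing dimension. Each of these is much smaller than the gain made at the same step.

\emph{Step 6.} So each frame divides $D$ by a power of $n$, and a bounded number of frames proves (ii).

\section{Technical results}\label{sect:tech}

We begin with three short lemmas. The first is a form of the classical extremal property of the ball for chord power integrals (see \cite{P}).

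\begin{lemma}\label{lem:riesz}
If $m\ge2$ and $A\subset\R^m$ is a convex body, then
\[
\E_u[I(A)-I(S_uA)]\ge\frac1m[I(A)-I(A^*)].
\]
\end{lemma}

\begin{proof}
Let $\ell(y)$ be the length of the chord over $y\in u^\perp$. Then
\[
I(A)-I(S_uA)=\int_Ax_u^2\,dx-\frac1{12}\int\ell^3dy,\qquad \int\ell^3dy=3\int_A\int_\R\mathbf 1_A(x+su)|s|\,ds\,dx .
\]
The average over $u$ is therefore $I(A)/m-c_m\iint_{A\times A}|x-x'|^{2-m}$, with $c_m>0$. This vanishes for $A^*$, and we conclude by (F4).
\end{proof}

The second lemma produces points in an iterated symmetral. Its hypothesis resembles sequential shattering in learning theory \cite{RST}.

\begin{lemma}\label{lem:game}
Let $L$ be a convex body, $e_1,\dots,e_n$ an orthonormal basis, and $x=\sum x_ke_k$. Start from $y_0=0$. In round $k$ we choose $t_k\in\R$, then an opponent chooses a sign, and $y_k:=y_{k-1}+(t_k\pm x_k)e_k$. If we can force $y_n\in L$, then $x\in S_{e_1}\cdots S_{e_n}L$.
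\end{lemma}

\begin{proof}
We claim that every position $y_k$ reachable under our strategy satisfies $y_k+\sum_{j>k}x_je_j\in S_{e_{k+1}}\cdots S_{e_n}L$. This holds for $k=n$. If it holds for both successors of $y_{k-1}$, the two resulting points span a segment of length $2|x_k|$ parallel to $e_k$. Applying $S_{e_k}$ gives the claim for $y_{k-1}$.
\end{proof}

The third lemma says that random marginals of a symmetrized set are accurate to second order. For related estimates see \cite{BCG,KR}.

\begin{lemma}\label{lem:marginal}
Let $m\ge10$, let $\theta$ be uniform on a set $E\subset S^{m-1}$ with $\sigma(E)=e^{-k}$, let $\theta^0\sim\sigma$, and let $\pm$ be an independent random sign. Then
\[
\E_u\,d(\pm\theta_u,\theta^0_u)^2\le C(1+k)^2/m^2 .
\]
\end{lemma}

\begin{proof}
We may assume $k\le m$. Let $P_j$ be the Gegenbauer polynomials of $S^{m-1}$, with $P_j(1)=1$, and let $N_j$ be the dimension of the space of spherical harmonics of degree $j$. The addition formula and Laplace's formula \cite{Mu} give
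\[
N_j\E_uP_j(\theta_u)P_j(\theta'_u)=P_j(\langle\theta,\theta'\rangle),\qquad P_j(\xi)=\E\bigl(\xi+i\sqrt{1-\xi^2}\,\zeta\bigr)^j,
\]
where $\zeta$ is a coordinate of a uniform point of $S^{m-2}$. Let $\theta'$ be an independent copy of $\theta$, and put $\xi:=\langle\theta,\theta'\rangle$ and $\beta:=\xi^2+(1-\xi^2)\zeta^2$. We bound $d^2$ by the $\chi^2$-divergence, which by Parseval's identity is $\sum_{j\ge1}N_{2j}(\E P_{2j}(\theta_u))^2$. Thus
\[
\E_u\,d(\pm\theta_u,\theta_u^0)^2\le\sum_{j\ge1}\E P_{2j}(\xi)\le\E P_2(\xi)+\E\frac{\beta^2}{1-\beta}.
\]
If $\theta$ were uniform on the sphere, $\beta$ would have the law of $\theta_1^2+\theta_2^2$. So $\Prob(\beta>t)\le e^k(1-t)^{(m-2)/2}$, and the last term is at most $C(1+k)^2/m^2$.

Next, $\E P_2(\xi)=\frac m{m-1}\|\E\,\theta\otimes\theta-{\rm Id}/m\|_{\rm HS}^2$. If $N$ is symmetric and traceless with $\|N\|_{\rm HS}=1$, two applications of Jensen's inequality give
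\[
\exp\Bigl(\frac m4\E\langle N\theta,\theta\rangle\Bigr)\le e^k\,\E\exp\Bigl(\frac m4\langle N\theta^0,\theta^0\rangle\Bigr)\le e^k\,\E e^{\langle NG,G\rangle/4}\le Ce^k .
\]
Hence $\E P_2(\xi)\le C(1+k)^2/m^2$ as well.
\end{proof}

The remaining three results are proved in Section \ref{sect:proofs}. The first finds a direction along which the fibers nearly maximize entropy for their variance.

\begin{lemma}\label{lem:fiber}
Let $X$ be a log-concave vector in $\R^n$ with $\Cov X\le R^2\,{\rm Id}$. Let $Y:=X+\sqrt t\,G$, where $0<t\le1$ and $G$ is independent of $X$. Every subspace $F$ of dimension $m\ge1$ contains a unit vector $u$ such that
\[
\frac12\log\bigl(2\pi e\,\E\Var(X_u\mid X_{u^\perp})\bigr)\le\Ent(Y_u\mid Y_{u^\perp})+C\sqrt{\frac{\log n}{mt^3}} .
\]
\end{lemma}

The next one turns averages into inclusions.

\begin{proposition}\label{prop:frames}
Let $K\subset\R^n$ be a convex body with $R^{-1}B\subset K\subset RB$, and let $\delta:=n^{-1/40}$. There are $2n$ Steiner symmetrizations that transform $K$ into a body $K'$ with
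\[
(M(K)+C\delta)^{-1}B\subset K'\subset(M^*(K)+C\delta)B .
\]
\end{proposition}

The last one is the inductive step for part (ii).

\begin{proposition}\label{prop:natural}
Let $m$ be large, $\e:=m^{-1/112}$, and let $A\subset\R^m$ be a convex body with $(1-\e)A^*\subset A\subset(1+\e)A^*$. Then
\[
\E_u[I(A^\natural)-I(A^*)]\le m^{-1/900}\Bigl(\E_u[I(A)-I(S_uA)]+\frac{2I(A^*)}{m^2}\Bigr).
\]
\end{proposition}

\section{Proof of Theorem \ref{thm:main}}\label{sect:main}

In each step, $K$ denotes the body produced by the preceding steps. When we symmetrize it along orthonormal vectors $u_1,\dots,u_n$, we write
\[
K_0:=K,\qquad K_i:=S_{u_i}K_{i-1},\qquad E_i:={\rm span}(u_1,\dots,u_i),\qquad F_i:=E_i^\perp .
\]

\subsection{The inclusions}

\subsubsection*{Step 1: $4n$ symmetrizations bound the radii and the covariance.}
By Theorem \ref{thm:KM}, after $3n$ steps $R^{-1}B\subset K\subset RB$, and these inclusions persist. The matrix $T:=\E X_K\otimes X_K$ has trace at most $R^2n$. Symmetrize along an orthonormal basis in which $T$ has constant diagonal. By \eqref{eq:steiner}, the operation $S_u$ keeps the block of $T$ on $u^\perp$, removes the mixed entries, and does not increase $\langle Tu,u\rangle$. So after these $n$ steps $T\le R^2\,{\rm Id}$, and this bound also persists.

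\subsubsection*{Step 2: After $n$ more steps the ellipsoid of inertia has almost minimal volume.}
Let $t:=n^{-1/4}$ and $Y^i:=X_{K_i}+\sqrt t\,G$. Choose $u_i\in F_{i-1}$ by applying Lemma \ref{lem:fiber} to $X_{K_{i-1}}$. Set $H_i:=\Ent(Y^i_{F_i}\mid Y^i_{E_i})$, so that $H_0=\Ent(Y^0)$ and $H_n=0$. The chain rule gives
\[
H_{i-1}=\Ent\bigl(Y^{i-1}_{u_i}\mid Y^{i-1}_{u_i^\perp}\bigr)+\Ent\bigl(Y^{i-1}_{F_i}\mid Y^{i-1}_{E_{i-1}}\bigr).
\]
By \eqref{eq:steiner} we may replace $Y^{i-1}$ with $Y^i$ in the last term. That term is then at least $H_i$, because conditioning reduces entropy.

Let $s_i^2:=\E\langle X_{K_n},u_i\rangle^2=\E\langle X_{K_i},u_i\rangle^2$. By \eqref{eq:steiner} and the choice of $u_i$,
\[
\frac12\log(2\pi e\,s_i^2)\le H_{i-1}-H_i+C\sqrt{\frac{\log n}{(n-i+1)t^3}} .
\]
With $\lambda:=1+R\sqrt t$ we have $\E\|Y^0\|_K^2\le\lambda^2n$. Therefore
\[
H_0\le-\E\log\bigl(\lambda^{-n}f_K(Y^0/\lambda)\bigr)\le\frac n2\log(2\pi e)+nR\sqrt t .
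\]
Summing over $i$, we find that $\bar s:=(s_1\cdots s_n)^{1/n}$ satisfies $\log\bar s\le Cn^{-1/8}\sqrt{\log n}$.

\subsubsection*{Step 3: After $n$ more steps $D(K)\le Cn^{8/9}$.}
The ellipsoid $\mathcal E:=\{\sum x_{u_i}^2/s_i^2\le1\}$ satisfies $\E\|X_K\|_{\mathcal E}^2=n$. As is well known, $n-1$ symmetrizations turn $\mathcal E$ into $\bar sB$. Indeed, if $\|u\|_{\mathcal E}=1/\bar s$, then $S_u\mathcal E$ is an ellipsoid with semi-axis $\bar su$, and one continues inside $u^\perp$.

Apply the same symmetrizations to $K$. Since $|S_u(aK)\cap S_u(b\mathcal E)|\ge|aK\cap b\mathcal E|$ for $a,b>0$, the quantity $\E\|X_K\|_{\mathcal E}^2$ does not increase when both bodies are symmetrized. The new body thus has $\E|X_K|^2\le n\bar s^2$, and the claim follows from \eqref{eq:D}.

\subsubsection*{Step 4: $M$ and $M^*$ are almost $1$, and (i) follows.}
Put $s:=n^{-1/54}$. The gauge of $K$ is $R$-Lipschitz, so (F3) gives $\sqrt n\,M(K)\le\sqrt n+R\sqrt{2D(K)}$. Hence $M(K)\le1+Cs^3$.

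To bound $M^*$ we add a drift to a Gaussian, in the spirit of \cite{Bo}. Write $G=\sqrt{1-s}\,G'+\sqrt s\,G''$ with $G',G''$ independent standard Gaussians. Let $p:=\nabla h_K(G')\in K$ and $\tilde X:=G+s^2\sqrt n\,p$. Conditioning on $G'$ and using the convexity of relative entropy, we get $2\KL(\tilde X\|\gamma)\le R^2s^3n$. The inequality $\KL(\tilde X\|f_K)\ge0$ reads
\[
\E|\tilde X|^2\le\E\|\tilde X\|_K^2+2\KL(\tilde X\|\gamma).
\]
Now $\|\tilde X\|_K\le\|G\|_K+s^2\sqrt n$, and $\E\langle G,p\rangle=\sqrt{1-s}\,\E h_K(G')\ge\sqrt{(1-s)(n-1)}\,M^*(K)$. Therefore
\[
1+2s^2(1-Cs)M^*(K)\le(M(K)+s^2)^2+R^2s^3\le1+2s^2+Cs^3 .
\]
So $M^*(K)\le1+Cs$. Proposition \ref{prop:frames} now proves (i), with at most $8n$ symmetrizations in all.

\subsection{The symmetric difference}

From now on $(1-\e_0)B\subset K\subset(1+\e_0)B$, where $\e_0:=n^{-1/55}$.

\subsubsection*{Step 5: A random frame divides the deficit by a power of $n$.}
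Let $u_1,\dots,u_n$ be a uniformly random orthonormal basis. We claim that
\begin{equation}\label{eq:contract}
\E D(K_n)\le Cn^{-1/2000}(D(K)+1).
\end{equation}
For $z\in E_i$, let $A_z:=(K_i-z)\cap F_i$, a slice of dimension $m=n-i$. Let $\hat K_i$ be obtained from $K_i$ by replacing each $A_z$ with $A_z^*$, so that $\hat K_0=B$. Given $u_1,\dots,u_i$, the vector $u=u_{i+1}$ is uniform on the sphere of $F_i$. The slices of $K_{i+1}$ and $\hat K_{i+1}$ over $z$ are $S_uA_z$ and $A_z^\natural$, respectively. Set
\[
a_i:=\E[I(K_i)-I(\hat K_i)],\qquad b_i:=\E I(\hat K_i),\qquad g_i:=\E[I(K_i)-I(K_{i+1})].
\]
By Fubini's theorem and Lemma \ref{lem:riesz}, for $m\ge2$,
\[
b_{i+1}-b_i=\E\int_{E_i}[I(A_z^\natural)-I(A_z^*)]\,dz\ge0,\qquad g_i\ge\frac{a_i}m .
\]
Hence $a_{i+1}\le a_i-g_i\le(1-1/m)a_i$, which gives $a_i\le\frac{n-i}na_0$. Also $\sum g_i\le a_0$.

Let $m_0:=\lceil n^{1-1/2000}\rceil$ and $j:=n-m_0$, and fix $i<j$. If $1-|z|^2\ge\sqrt{\e_0}$, then $A_z$ lies between two centered balls whose radii have ratio at most $1+C\sqrt{\e_0}\le1+m^{-1/112}$. So Proposition \ref{prop:natural} applies to $A_z$.

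The other slices lie in $\{x\in(1+\e_0)B:|x_{F_i}|^2\le2\sqrt{\e_0}\}$. The uniform measure on $B$ is a projection of that on $S^{n+1}$, and $m/n\gg\sqrt{\e_0}$. So by (F1) this set has volume at most $2e^{\e_0n-cm}|B|\le n^{-3}|B|$.

For every slice, $I(A_z^*)\le I(A_z^\natural)\le2|A_z|$. We conclude that
\[
b_{i+1}-b_i\le n^{-1/1000}\bigl(g_i+C|B|/m^2\bigr).
\]
Summing over $i<j$,
\[
\E I(K_n)-I(B)\le a_j+b_j-b_0\le\frac{m_0}na_0+n^{-1/1000}\Bigl(a_0+\frac{C|B|}{m_0}\Bigr).
\]
Since $a_0=I(K)-I(B)$ and $I(B)\ge|B|/2$, this and \eqref{eq:D} give \eqref{eq:contract}.

\subsubsection*{Step 6: Conclusion.}
Choose a basis for which $D(K_n)$ is at most its mean. The inclusions are preserved, so we can repeat Step 5. Initially $D(K)\le n$, so $2001$ repetitions give $D\le Cn^{-1/2000}$. By \eqref{eq:pinsker}, this proves (ii) with $C_0=2009$.\qed

\section{Proofs of the technical results}\label{sect:proofs}

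\subsection{Proof of Lemma \ref{lem:fiber}: nearly Gaussian fibers}

The density of $Y$ is $e^{-\Psi}$, where $\Psi$ is smooth and $0\le\nabla^2\Psi\le t^{-1}{\rm Id}$. All functions below are evaluated at $Y$.

We first show that $\Delta_F\Psi$, the Laplacian along $F$, is concentrated. Let $\xi:=(\nabla\Psi)_F$. Integration by parts gives $\E|\xi|^2=\E\Delta_F\Psi\le m/t$, and
\[
\E\bigl(\Delta_F\Psi-|\xi|^2\bigr)^2=\E\bigl({\rm div}\,\xi-\langle\xi,\nabla\Psi\rangle\bigr)^2=\E\bigl[\tr((\nabla\xi)^2)+\langle\nabla^2\Psi\,\xi,\xi\rangle\bigr]\le\frac{2m}{t^2}.
\]
The gradient of $|\xi|^2$ has length at most $2|\xi|/t$, so (F2) gives $\Var|\xi|^2\le Cmt^{-3}\log n$. Hence $\Var\Delta_F\Psi\le Cmt^{-3}\log n$.

If $u$ is uniform on the sphere of $F$, then at each point $\Psi_{uu}$ has mean $\Delta_F\Psi/m$ and variance at most $2/(mt^2)$. So there is a unit vector $u\in F$ such that
\[
\E(\Psi_{uu}-a)^2\le\eta^2:=\frac{C\log n}{mt^3},\qquad\text{where }a:=\E\Psi_{uu}=\E\Psi_u^2 .
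\]

Now condition on $Y_{u^\perp}$, and let $v$ be the conditional variance of $Y_u$. Conditionally, $\Cov(Y_u,\Psi_u)=1$. So (F2) in dimension one yields
\[
av-1=\Cov(Y_u,\,aY_u-\Psi_u\mid Y_{u^\perp})\le Cv\,\E\bigl[(a-\Psi_{uu})^2\mid Y_{u^\perp}\bigr]^{1/2}.
\]
By log-concavity, $\E v^2\le\E(Y_u-\E Y_u)^4\le C$. Hence $\E v\le(1+C\eta)/a$. Moreover,
\[
\E\Var(X_u\mid X_{u^\perp})=\E\Var(Y_u\mid X_{u^\perp},G)\le\E v .
\]
Finally, Stam's inequality on each line and Jensen's inequality give $\Ent(Y_u\mid Y_{u^\perp})\ge\frac12\log(2\pi e/a)$. These three bounds prove the lemma.\qed

\subsection{Proof of Proposition \ref{prop:frames}}

Write $M:=M(K)$ and $M^*:=M^*(K)$, and consider the set of flat vectors
\[
\F:=\Bigl\{x\in\R^n:|x|\le1,\ \sum x_k^4\le\frac1{\delta n}\Bigr\}.
\]
Let $U$ be uniform in $SO(n)$, with columns $e_1,\dots,e_n$, and let $K_U:=S_{e_1}\cdots S_{e_n}K$. In Steps a--c we show that, with positive probability,
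\begin{equation}\label{eq:flat}
h_{K_U}(Ux)\le M^*+C\delta,\qquad\|Ux\|_{K_U}\le M+C\delta\qquad\forall\,x\in\F .
\end{equation}
Both functions are $R$-Lipschitz. So it suffices to treat a $\delta$-net $\mathcal N\subset\F$ with at most $(3/\delta)^n$ points.

\subsubsection*{Step a: The support function at flat vectors.}
A Steiner symmetral is contained in the Minkowski average of the body and its mirror image. Averaging over independent signs, we get
\begin{equation}\label{eq:mink}
h_{K_U}(Ux)\le\E_\pm h_K\Bigl(\sum\pm x_ke_k\Bigr).
\end{equation}
As a function of $U$, the right side has mean $M^*|x|$ and Lipschitz constant at most $R\max|x_k|\le R(\delta n)^{-1/4}$. By (F1), it exceeds $M^*+\delta$ with probability at most $2\exp(-cn\delta^2\sqrt{\delta n})$. So the first bound in \eqref{eq:flat} holds on $\mathcal N$ with probability $1-o(1)$.

\subsubsection*{Step b: One round of the game.}
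We regularize the gauge by
\[
V(x):=\min_z\Bigl\{\frac12\|z\|_K^2+\frac{|x-z|^2}{2\delta}\Bigr\}+R^4\delta|x|^2 .
\]
This function is $C^{1,1}$ and, with $L:=2/\delta$,
\[
\tfrac12\|x\|_K^2\le V(x)\le\tfrac12\|x\|_K^2+R^4\delta|x|^2,\qquad|\nabla V(x)|\le C|x|,\qquad\delta\,{\rm Id}\le\nabla^2V\le L\,{\rm Id}.
\]
Fix $y\in\R^n$, $r\in[\delta,1]$, and a subspace $F$ of dimension $m\ge\delta^5n$. Let $\theta$ be uniform on the sphere of $F$. For a unit vector $e\in F$, let $\omega$ be uniform on the sphere of $F\cap e^\perp$. Define
\[
\bar V(\rho):=\E V(y+\rho\theta),\qquad b:=\E\nabla V(y+r\theta),
\]
\[
g_e(s):=\E V(y+se+r\omega),\qquad\phi_s(e):=g_e(s)-s\langle b,e\rangle .
\]
The mean of $\phi_s(e)$ over $e$ is $\bar V(\sqrt{r^2+s^2})$.

Since $\bar V'(0)=0$ and $\delta\le\bar V''\le L$, the number $a:=\bar V'(r)/r$ lies in $[\delta,L]$. The increment $h:=\sqrt{r^2+s^2}-r$ satisfies $2rh=s^2-h^2$, so Taylor's formula gives
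\begin{equation}\label{eq:taylor}
\Bigl|\bar V(\sqrt{r^2+s^2})-\bar V(r)-\frac a2s^2\Bigr|\le\frac{Ls^4}{r^2}.
\end{equation}

Next we bound the Lipschitz constant of $\phi_s$. Put $z:=y+se+r\omega$. Rotating $e$ towards a unit vector $e'\in F\cap e^\perp$, we find
\[
\partial_{e'}\phi_s(e)=s\langle\E\nabla V(z)-b,e'\rangle-r\,\E\bigl[\langle\omega,e'\rangle\,\partial_eV(z)\bigr].
\]
One can couple $\theta$ and $\omega$ so that $\E|\theta-\omega|\le\sqrt{2/m}$. Hence $|\E\nabla V(z)-b|\le L(|s|+\sqrt{2/m})$. The last expectation in the display is the covariance of a $1$-Lipschitz and an $L$-Lipschitz function of $\omega$, so it is $O(L/m)$ by (F1). Thus
\begin{equation}\label{eq:lip}
{\rm Lip}(\phi_s)\le CL(s^2+1/m).
\end{equation}
The same coupling shows that $|\partial_s\phi_s(e)|\le CL$ for $|s|\le1$.

Call $e$ \emph{good} if $|\langle b,e\rangle|\le\delta^5|b|$ and
\[
\bigl|\phi_s(e)-\bar V(\sqrt{r^2+s^2})\bigr|\le\delta^2(s^2+1/m)\qquad\forall\,|s|\le1 .
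\]
Apply (F1) and \eqref{eq:lip} for $s$ in a grid of mesh $n^{-2}$. This shows that a uniform $e$ is bad with probability at most $Cn^2\exp(-c\delta^{10}m)\le\exp(-\delta^{16}n)$.

Now let $|\xi|\le\delta^4$. If $e$ is good, we choose $t:=-\langle b,e\rangle/a$. Suppose that $|y|\le C$. Then $|t|\le C\delta^4$, and for $s=t\pm\xi$ we obtain from \eqref{eq:taylor}
\[
g_e(s)\le\bar V(r)+\frac a2(\xi^2-t^2)+2\delta^2(s^2+1/m).
\]
Since $s^2\le2t^2+2\xi^2$ and $a\ge8\delta^2$, another use of \eqref{eq:taylor} gives
\begin{equation}\label{eq:good}
g_e(t\pm\xi)\le\bar V(\sqrt{r^2+\xi^2})+5\delta^2(\xi^2+1/m).
\end{equation}
If $e$ is bad, we choose $t$ to be the minimizer of $g_e$. Then $g_e(t\pm\xi)\le g_e(0)+L\xi^2/2$, and \eqref{eq:lip} with $s=0$ gives
\begin{equation}\label{eq:bad}
g_e(t\pm\xi)\le\bar V(\sqrt{r^2+\xi^2})+CL(\xi^2+1/m).
\end{equation}

\subsubsection*{Step c: The gauge at flat vectors.}
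Fix $x\in\mathcal N$ and let $r_k^2:=\sum_{j>k}x_j^2$. We play the game of Lemma \ref{lem:game} in the rounds $k=1,\dots,k_*$ for which $r_k\ge\delta$ (possibly $k_*=0$). In round $k$ we choose $t_k$ as in Step b, with
\[
y=y_{k-1},\qquad F=\{e_1,\dots,e_{k-1}\}^\perp,\qquad e=e_k,\qquad r=r_k,\qquad\xi=x_k .
\]
This is allowed: $|x_k|\le(\delta n)^{-1/4}\le\delta^4$, and $\delta^4\le r_k^4\le(n-k)/(\delta n)$ gives $m\ge\delta^5n$.

For a fixed sequence of signs, $y_{k-1}$ depends only on $e_1,\dots,e_{k-1}$. Given these vectors, $e_k$ is uniform on the sphere of $F$. So the probability of at least $q:=\lceil\delta^{-17}\rceil$ bad rounds is at most $n^q\exp(-q\delta^{16}n)\le e^{-n/(2\delta)}$. There are at most $(6/\delta)^n$ choices of $x$ and of the signs. Hence, with probability $1-o(1)$, every play has fewer than $q$ bad rounds. Assume that this is the case.

Let $\Phi_k$ be the average of $V(y_k+r_k\omega)$ over unit vectors $\omega\perp e_1,\dots,e_k$. Then $\Phi_0\le M^2/2+C\delta$, and $\Phi_k\ge V(y_k)\ge\|y_k\|_K^2/2$ by convexity. In round $k$,
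\[
\Phi_{k-1}=\bar V(\sqrt{r^2+\xi^2}),\qquad\Phi_k=g_e(t\pm\xi).
\]
So \eqref{eq:good} and \eqref{eq:bad} give, by induction on $k\le k_*$,
\[
\Phi_k-\Phi_0\le5\delta^2(2+\log n)+CLq\Bigl(\frac1{\sqrt{\delta n}}+\frac1{\delta^5n}\Bigr)\le\delta .
\]
Here we used $n=\delta^{-40}$. The inductive hypothesis supplies the bound $|y_{k-1}|\le C$ needed for \eqref{eq:good}.

Thus $y_{k_*}\in(M+C\delta)K$. Let $\tilde x:=(x_1,\dots,x_{k_*},0,\dots,0)$, and take $t_k=0$ for $k>k_*$. Lemma \ref{lem:game} gives $\|U\tilde x\|_{K_U}\le M+C\delta$. Since $|x-\tilde x|=r_{k_*}\le2\delta$, this completes the proof of \eqref{eq:flat}.

\subsubsection*{Step d: From flat vectors to all vectors.}
Fix $U$ satisfying \eqref{eq:flat}, and use coordinates in the basis $e_k$. The vectors $v_1,\dots,v_n$ given by
\[
\langle v_j,e_k\rangle=\sqrt{2/n}\,\cos(2\pi jk/n-\pi/4)
\]
form an orthonormal basis. Set $K':=S_{v_1}\cdots S_{v_n}K_U$, and let $x=\sum x_jv_j$.

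If $|x|=1$, the random vector $z=\sum\pm x_jv_j$ satisfies $\E\sum z_k^4\le12/n$. So $z\in\F$ with probability at least $1-12\delta$. As in \eqref{eq:mink}, we get $h_{K'}(x)\le\E h_{K_U}(z)\le M^*+C\delta$.

For the other inclusion, let $Q(z):=|z|^2+\delta n\sum z_k^4$. Then
\[
\{Q\le1\}\subset\F\subset(M+C\delta)K_U,\qquad\partial_{v_j}^2Q(z)\le2+24\delta|z|^2 .
\]
Suppose $(1+48\delta)|x|^2\le1$, and play the game in the basis $v_j$. In round $j$, let $z$ minimize $Q$ on $y_{j-1}+{\rm span}(v_j,\dots,v_n)$, and choose $t_j:=\langle z,v_j\rangle$. As long as $Q(z)\le1$, we have $Q(z\pm x_jv_j)\le Q(z)+(1+48\delta)x_j^2$. So the minimum, which starts at $0$, increases by at most $(1+48\delta)x_j^2$ in this round. Hence $Q(y_n)\le1$, and Lemma \ref{lem:game} gives $x\in(M+C\delta)K'$.\qed

\subsection{Proof of Proposition \ref{prop:natural}}

By scaling we assume $A^*=B$. Put
\[
g:=\E_u[D(A)-D(S_uA)]+\frac1m .
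\]
Lemma \ref{lem:riesz} gives $g\ge(1+D(A))/m$. By \eqref{eq:D}, we must show that $\E_uD(A^\natural)\le m^{-1/900}g$.

Let $\Lambda:=\log m$ and $\kappa:=\e^{1/4}$. We write $\alpha\lesssim\beta$ if $\alpha\le\Lambda^C\beta$, and we call a quantity \emph{negligible} if it is $O(m^{-p})$ for every $p$.

Let $X:=X_A$ and $f:=f_A=e^{-W}\gamma$, where $W(x)=\frac12(\|x\|_A^2-|x|^2)$. Let $X'$ and $f'$ correspond to $S_uA$, and $X^\natural$ and $W^\natural$ to $A^\natural$. The gauge of $A$ is $(1-\e)^{-1}$-Lipschitz. With Euler's identity, this gives
\begin{equation}\label{eq:W}
|W|\le2\e|x|^2,\qquad|\nabla W|^2\le\frac{\|x\|_A^2}{(1-\e)^2}-2\|x\|_A^2+|x|^2\le C\e|x|^2\quad\text{a.e.}
\end{equation}
Also, $W^2e^{-W}\le C(1+|W|)(1-e^{-W}-We^{-W})$, and the last factor has Gaussian integral $D(A)$. Since $|W|\le8\e m$ when $|x|\le2\sqrt m$, we get
\begin{equation}\label{eq:W2}
\E W(X)^2\le C\e mD(A)+\text{negligible}.
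\end{equation}
Both \eqref{eq:W} and \eqref{eq:W2} hold for $A^\natural$ as well.

\subsubsection*{Step a: $W$ is almost constant on most lines.}
For $y\in u^\perp$, let $w(s):=W(y+su)$. Call the line $y+\R u$ \emph{good} if $\sqrt m/2\le|y|\le2\sqrt m$ and $w$ is $\kappa$-Lipschitz on $J:=[-2\Lambda,2\Lambda]$. We claim that, on average over $u$, the bad lines and the set $\{|x_u|>\Lambda\}$ have negligible $f$-mass. The same then holds for $f'$.

By (F1) and the concentration of $\|X\|_A$, only the Lipschitz condition needs an argument. Suppose that it fails and that $|y|\le2\sqrt m$. Given $s\in J$, let $s_0$ be a nearest point in the closure of $\{\tau\in J:|w'(\tau)|>\kappa\}$. Then $|w(s)-w(s_0)|\le4\kappa\Lambda$. By convexity, $w'(\tau)+\tau$ is nondecreasing. So $|w'|>\kappa/2$ almost everywhere on some interval of length $1/m$ within distance $2/m$ of $s_0$. Since $|w'|\le C\sqrt m$ near $s_0$, it follows that
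\[
\int_Jf(y+su)\,ds\le e^{C\Lambda^2}\int_{\{|w'|>\kappa/2\}}f(y+\tau u)\,d\tau .
\]
By \eqref{eq:W} and (F1), $\E_u\Prob(|\partial_uW(X)|>\kappa/2)\le Ce^{-c\kappa^2/\e}$. As $\kappa^2/\e=m^{1/224}$, the claim follows.

Below, $\E'$ denotes integration over the good lines against $e^{-w(0)}d\gamma(y)$, followed by the average over $u$.

\subsubsection*{Step b: Stability on a good line.}
Let $\varphi(s):=s^2/2+w(s)$, a convex function, and let $e^{-\varphi^*}$ be the rearrangement of $e^{-\varphi}$. For $s>0$ there is a midpoint $z=z(s)$ with $\varphi(z+s)=\varphi(z-s)=\varphi^*(s)$. For $s\le\Lambda$ we can take $|z|\le\kappa$, because the equation reads
\[
2zs=w(z-s)-w(z+s).
\]
Put $q(s):=w(s)-w(-s)$. The equation gives $|2zs+q(s)|\le2\kappa|z|$, so
\begin{equation}\label{eq:mid}
\frac{|q(s)|}{3s}\le|z(s)|\le\frac{|q(s)|}s\qquad\text{for }2\kappa\le s\le\Lambda .
\end{equation}
Averaging the two expressions for $\varphi^*(s)$, we also get, for $s\le\Lambda$,
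\begin{equation}\label{eq:even}
\Bigl|\varphi^*(s)-\frac{\varphi(s)+\varphi(-s)}2\Bigr|\le\frac{z^2}2+\kappa|z|\le2\kappa|z| .
\end{equation}
By the layer-cake formula, the second moment on the line drops by
\[
\int s^2(e^{-\varphi}-e^{-\varphi^*})\,ds=\int_0^\infty2s\,z(s)^2\,(\varphi^*)'(s)\,e^{-\varphi^*(s)}ds .
\]
On $[1,2]$ we have $(\varphi^*)'\ge\varphi^*(1)-\varphi^*(0)\ge1/4$ and $\varphi^*\le w(0)+3$. The drop is nonnegative on every line, so \eqref{eq:mid} yields
\begin{equation}\label{eq:odd}
\E'\int_1^2q(s)^2ds\le Cg .
\end{equation}

\subsubsection*{Step c: The odd part controls all increments.}
We show that
\begin{equation}\label{eq:incr}
\E'\bigl(w(s)-w(0)\bigr)^2\lesssim g\qquad\forall\,|s|\le\Lambda .
\end{equation}
Let $(\theta,u)$ be a uniform orthonormal pair, and define
\[
\omega_r(\alpha):=\bigl\|e^{-W(r\theta)/2}-e^{-W(r\cos\alpha\,\theta+r\sin\alpha\,u)/2}\bigr\|_{L^2}.
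\]
By rotation invariance, $\omega_r$ is even and subadditive.

Let $\sqrt m/2\le r\le2\sqrt m$. As $s$ runs over $[1,2]$, the angle $2\arctan(s/r)$ covers an interval of length at least $1/r$, with speed comparable to $1/r$. For $0\le\alpha\le1/(2r)$, average the inequality $\omega_r(\alpha)\le\omega_r(\alpha+\beta)+\omega_r(\beta)$ over $\beta$ in the left half of this interval. Using subadditivity once more, we obtain
\begin{equation}\label{eq:subadd}
\omega_r(\alpha)^2\le C\Lambda^2\int_1^2\omega_r\bigl(2\arctan(s/r)\bigr)^2ds\qquad\forall\,|\alpha|\le\Lambda/r .
\end{equation}

If $y$ is Gaussian in $u^\perp$ and $r=|y|$, then $(y/r,u)$ is such a pair, independent of $r$. By homogeneity, $\hat w(s):=w(s)/(1+s^2/r^2)$ is the value of $W$ at the radial projection of $y+su$ on the sphere of radius $r$. On every line,
\[
|\hat w(s)-w(s)|=|\hat w(s)|\,s^2/r^2\le2\e s^2,\qquad|\hat w(s)-\hat w(-s)|\le|q(s)| .
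\]
Integrate \eqref{eq:subadd}, with $\alpha=\arctan(s/r)$, against the law of $r$ on $[\sqrt m/2,2\sqrt m]$. On the right, the good lines contribute at most $C\Lambda^2g$ by \eqref{eq:odd}, and the bad lines a negligible amount by Step a. On the left we keep only the good lines, where $|\hat w(s)-w(0)|\le1$. Hence $\E'(\hat w(s)-w(0))^2\lesssim g$. Finally, by \eqref{eq:W2},
\[
\E'\bigl(\hat w(s)-w(s)\bigr)^2\lesssim m^{-2}\bigl(1+\E W(X)^2\bigr)\lesssim g .
\]
This proves \eqref{eq:incr}.

\subsubsection*{Step d: $f'$ is close to the even part of $f$.}
Let $\tilde f(y+su):=\frac12[f(y+su)+f(y-su)]$. This is the geometric mean of the two values times $\cosh(q(s)/2)$. So, on a good line and for $\sqrt\kappa\le|s|\le\Lambda$, \eqref{eq:mid} and \eqref{eq:even} give
\[
|\log(f'/\tilde f)|\le2\sqrt\kappa\,|q|+q^2\le3\sqrt\kappa\,|q| .
\]
By \eqref{eq:incr}, this region contributes $\lesssim\kappa g$ to $\E_u\,d(f',\tilde f)^2$.

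For $|s|\le\sqrt\kappa$, the function $e^{-\varphi^*}$ agrees with the rearrangement of the restriction of $e^{-\varphi}$ to $[-2\sqrt\kappa,2\sqrt\kappa]$, since $|z|\le\kappa$. On this interval, neither rearranging nor taking the even part increases the Hellinger distance to $e^{-w(0)-s^2/2}$. So this region contributes at most
\[
C\,\E'\int_{|s|\le2\sqrt\kappa}\bigl(w(s)-w(0)\bigr)^2ds\lesssim\sqrt\kappa\,g .
\]
The rest is negligible by Step a. Passing to marginals, we conclude that
\begin{equation}\label{eq:linear}
\E_u\,d(X'_u,\pm X_u)^2\le\E_u\,d(f',\tilde f)^2\lesssim\sqrt\kappa\,g .
\end{equation}

\subsubsection*{Step e: The even part has an almost Gaussian marginal.}
Write $X=\chi_{m+2}\,r\theta$, where $|\theta|=1$ and $r\theta$ is uniform on $A$. The variable $v:=r^m$ has density $\mu(v):=\sigma(\{\theta:v^{1/m}\theta\in A\})$. Given $r$, the vector $\theta$ is uniform on a set of measure $e^{-k}$, where $k:=-\log\mu(v)$.

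If $\theta^0\sim\sigma$, then $\chi_{m+2}\theta^0_u$ has density $(1+\frac{s^2-1}m)\gamma(s)$, whose Hellinger distance to $\gamma$ is at most $C/m$. Also $d(rG_u,G_u)\le C|\log r|$. Conditioning on $r$ and applying Lemma \ref{lem:marginal}, we get
\[
\E_u\,d(\pm X_u,G_u)^2\le\frac C{m^2}\,\E(1+k^2+\log^2v).
\]
Since $\mu\le1$ and $v\le e^{\e m}$, we have $\Prob(\log v<-\tau)\le e^{-\tau}$ and $\Prob(k>\e m+\tau)\le e^{-\tau}$ for $\tau>0$. Next, $\E\log v\le\frac m2(\E r^2-1)\le D(A)$. Comparing $\mu$ with the probability density $(1+v)^{-2}$ gives $\E k\le2\E\log(1+v)\le C(1+D(A))$. Hence $\E(1+k^2+\log^2v)\le C\e m(1+D(A))$, and so $\E_u\,d(\pm X_u,G_u)^2\le C\e g$. Together with \eqref{eq:linear}, this gives
\begin{equation}\label{eq:hell}
\E_u\,d(X'_u,G_u)^2\lesssim\sqrt\kappa\,g .
\end{equation}

\subsubsection*{Step f: The marginal controls $A^\natural$.}
The variables $X^\natural_u$ and $X'_u$ have the same density $p$. By the chain rule, and (F3) on each hyperplane orthogonal to $u$,
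\begin{equation}\label{eq:chain}
D(A^\natural)\le\KL(p\|\gamma)+\frac12\E|\nabla_yW^\natural(X^\natural)|^2 .
\end{equation}
We also use the identity
\[
\E(\partial_uW(X))^2=4\int(\partial_u\sqrt f)^2-2+\E X_u^2 .
\]
No term on the right increases when $A$ is replaced by $A^\natural$. For the integral, this follows from (F4), applied first on lines and then to difference quotients between parallel hyperplanes. By \eqref{eq:W}, it follows that
\begin{equation}\label{eq:fisher}
\E_u\E(\partial_uW^\natural(X^\natural))^2\le C\e,\qquad \sup p\le\int|\partial_uf_{A^\natural}|\le C\sqrt m .
\end{equation}

Let $\rho:=p/\gamma$. For $|s|\le\Lambda$ we have $\log\rho\le C\Lambda^2$, hence $\rho\log\rho-\rho+1\le C\Lambda^2(\sqrt\rho-1)^2$. For $|s|>\Lambda$ we have $\log\rho\le Cs^2$, so this range is negligible on average over $u$. Thus \eqref{eq:hell} gives $\E_u\KL(p\|\gamma)\lesssim\sqrt\kappa\,g$.

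The function $W^\natural(y+su)$ is $2$-homogeneous and depends only on $|y|$ and $s$. Hence $|y|\,|\nabla_yW^\natural|=|2W^\natural-s\,\partial_uW^\natural|$. The region where $|y|<\sqrt m/2$ or $|s|>\Lambda$ contributes negligibly to \eqref{eq:chain}. So \eqref{eq:W2} and \eqref{eq:fisher} give
\[
\E_u\E|\nabla_yW^\natural(X^\natural)|^2\lesssim\e\,\E_uD(A^\natural)+\e/m .
\]
Average \eqref{eq:chain} over $u$, and absorb the term $\e\,\E_uD(A^\natural)$ into the left side. We obtain $\E_uD(A^\natural)\lesssim\sqrt\kappa\,g=m^{-1/896}g$, which proves the proposition for large $m$.\qed

\end{document}
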